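\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Absorption of Internal Gravity Waves at a Critical Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2D inviscid Boussinesq equations in a channel, near any smooth monotone shear flow that has a critical level and Richardson number above $1/4$. Waves are generated by a corrugation of the bottom, of height $\e$, which is raised on a time scale $T$. We prove that the solution exists up to time $T$, and that its amplitude expansion converges, whenever $\e T^{3/2}$ is small. If $T\to\infty$ and $\e T^{3/2}\to0$, the nonlinear flow obeys the absorption law of Booker and Bretherton. The time $T\sim\e^{-2/3}$, predicted by formal asymptotics, is sharp: on this scale the critical layer converges to a nonlinear hydrostatic flow and can emit new harmonics of the same order as the incident wave.
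\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the inviscid Boussinesq equations for a velocity $u$ and a buoyancy $\theta$,
\begin{equation}\label{eq:B}
\p_tu+u\cdot\nabla u+\nabla P=\theta e_2,\qquad \p_t\theta+u\cdot\nabla\theta=0,\qquad \nabla\cdot u=0,
\end{equation}
in the channel $\{x\in\T,\ a+\e h(t/T,x)<y<b\}$, where $\T=\R/2\pi\mathbb Z$ and $a<0<b$. Both walls are material curves. The corrugation is a real function
\[
h(\tau,x)=\sum_{1\le|k|\le K}h_k(\tau)e^{ikx},\qquad h_k\in C_c^\infty((0,\infty)).
\]
At time zero, $u=(U(y),0)$ and $\theta=\bar\theta(y)$, with $\bar\theta'=N^2$. Throughout, $U$ and $N$ are smooth on $I=[a,b]$ and satisfy
\begin{equation}\label{eq:H}
U(0)=0,\qquad U'>0,\qquad N^2>\tfrac14(U')^2\quad\text{on }I.
\end{equation}
The last inequality is the Miles--Howard condition, \cite{Miles,Howard}. The line $y=0$, on which the flow is at rest relative to the corrugation, is the \emph{critical level}. We set
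\[
\mu=\Big(\frac{N(0)^2}{U'(0)^2}-\frac14\Big)^{1/2},\qquad \sigma=\e T^{3/2}.
\]

\subsection{Motivation and literature}

Booker and Bretherton, \cite{BB}, found in 1967 that a linear internal wave loses all but a fraction $e^{-2\pi\mu}$ of its momentum flux when it crosses a critical level, although there is no dissipation. This mechanism underlies the theory of wave drag in the atmosphere and of tides in stars. However, their stationary wave is unbounded at the critical level, so the linearization cannot be valid for all times. We address the question of whether, and for how long, solutions of \eqref{eq:B} follow it.

\begin{itemize}
\item Formal asymptotics predict a nonlinear layer of thickness $\e^{2/3}$ at times of order $\e^{-2/3}$. Brown and Stewartson, \cite{BS}, computed the first terms of an expansion in this layer and found a reflected wave. See also \cite{Maslowe,Grimshaw} and the simulations in \cite{WD}. These works contain no error estimates.
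\item The unforced linearized equations are treated rigorously by Yang and Lin, \cite{YL}, by Bianchini, Coti Zelati and Dolce, \cite{BCD}, and, in a channel, by Coti Zelati and Nualart, \cite{CN}, and Enciso and Nualart, \cite{EN}. By \cite{CN}, already Couette flow has infinitely many neutral eigenvalues under \eqref{eq:H}.
\item Bedrossian, Bianchini, Coti Zelati and Dolce, \cite{BBCD}, control Gevrey perturbations of stratified Couette flow on $\T\times\R$ up to times of order $\e^{-2}$. Their problem is unforced, and gradients grow like $\e t^{1/2}$. A wave that keeps arriving at one level produces gradients of size $\e t^{3/2}$.
\item Bianchini, Dalibard and Saint-Raymond, \cite{BDS}, justify a weakly nonlinear theory for a different singularity of internal waves, the near-critical reflection from a slope, in the presence of viscosity.
\end{itemize}
To our knowledge, neither the absorption law nor its time of validity has been established for the nonlinear equations, even for Couette flow.

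\subsection{Strategy and main results}

We label each level set of $\theta$ by its initial height $r\in I$ and describe the flow by $Z=(\eta,w,v)(t,x,r)$, where
\begin{equation}\label{eq:iso}
\theta(t,x,r+\eta)=\bar\theta(r),\qquad u(t,x,r+\eta)=(U(r)+w,\ v).
\end{equation}
The constants in the following theorems depend only on $I,U,N$ and $h$.

\begin{thm}[Existence up to the critical time]\label{thm:exist}
There are $\sigma_0,C>0$ such that, if $T\ge1$ and $0<\sigma\le\sigma_0$, then \eqref{eq:B} has a unique $C^1$ solution on $[0,T]$. It is of the form \eqref{eq:iso}, with a uniformly convergent expansion $Z=\sum_{j\ge1}\e^jZ^{(j)}$ in which $Z^{(1)}$ solves the linearized problem. Moreover,
\begin{equation}\label{eq:main}
|Z|\le\frac{C\sigma}{T},\qquad |\p_r\eta|\le C\sigma,\qquad |Z-\e Z^{(1)}|\le\frac{C\e\sigma}{(|r|+1/T)^{1/2}}.
\end{equation}
\end{thm}

For $k\ne0$, we call a solution of the stationary Taylor--Goldstein equation
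\[
(U^2\phi')'+(N^2-k^2U^2)\phi=0\quad\text{on }I\setminus\{0\}
\]
\emph{causal} if there are constants $\alpha^\pm$, the same on both sides of $0$, such that
\begin{equation}\label{eq:causal}
\phi=\alpha^+U^{-\frac12+i\mu}+\alpha^-U^{-\frac12-i\mu}+o(|r|^{-1/2})\quad\text{as }r\to0.
\end{equation}
Here $\arg U=-\pi\sgn k$ for $r<0$. This is the connection rule of \cite{BB}. We show that exactly one causal solution $\phi_k$ has $\phi_k(a)=1$ and $\phi_k(b)=0$, and that its coefficients satisfy $|\alpha_k^+|=|\alpha_k^-|>0$. The Booker--Bretherton wave is
\[
\eta^B=\sum_kh_k(t/T)\phi_k(r)e^{ikx},\qquad Z^B=(\eta^B,\,-U\p_r\eta^B,\,U\p_x\eta^B).
\]

\begin{thm}[Absorption]\label{thm:abs}
Uniformly for $\sigma\le\sigma_0$, $t\in[0,T]$ and $x\in\T$,
\[
\sup_{|r|\ge R/T}|r|^{1/2}\,|\e^{-1}Z-Z^B|\le C\sigma+o(1)\quad\text{as }T,R\to\infty.
\]
For fixed $y\in(a,b)\setminus\{0\}$ and $T\to\infty$, the $x$-averaged momentum flux satisfies
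\[
\e^{-2}\langle u_1u_2\rangle_x=\mathbf 1_{y<0}\,4\mu U'(0)\sinh(2\pi\mu)\sum_{k\ge1}k|\alpha_k^+|^2|h_k(t/T)|^2+O(\sigma)+o(1).
\]
\end{thm}

If $\sigma$ does not tend to zero, the nonlinearity survives in the limit.

\begin{thm}[The nonlinear critical layer]\label{thm:layer}
Fix $\sigma\le\sigma_0$ and let $T\to\infty$ along a sequence for which $T^{i\mu}$ converges. Then $T(\eta,w)(T\tau,x,R/T)$ converges locally uniformly on $[0,1]\times\T\times\R$. The limit $(\eta_*,w_*)$ depends on the sequence only through $\lim T^{i\mu}$. It is a convergent power series in $\sigma$ and a classical solution of the hydrostatic equations
\begin{equation}\label{eq:hyd}
\begin{aligned}
(\p_\tau+U'(0)R\p_x)\p_R\eta_*+\p_x(w_*+w_*\p_R\eta_*)&=0,\\
(\p_\tau+U'(0)R\p_x)\p_Rw_*+\p_x(U'(0)w_*+w_*\p_Rw_*)&=N(0)^2\p_x\eta_*.
\end{aligned}
\end{equation}
\end{thm}

\begin{thm}[Sharpness]\label{thm:sharp}
In each of the following cases there are $c_*,\sigma_1,T_1>0$ such that the stated bound holds for $\sigma\le\sigma_1$ and $T\ge T_1$.
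\begin{enumerate}
\item If $h\not\equiv0$ on $[0,1]\times\T$, then $\sup|\p_r\eta|\ge c_*\sigma$.
\item Let $h=f(\tau)\cos((k+1)x)+g(\tau)\cos x$, where $k\ge k_0(\mu)$, $f=1$ on $[\frac12,1]$, $g=0$ on $[0,\frac12]$ and $g\not\equiv0$ on $[\frac12,1]$. Then the $k$-th Fourier coefficient of $w$, which vanishes in the linear theory, satisfies
\[
\max_{t\le T}\ \max_{r\in\{a,b\}}|w_k(t,r)|\ge c_*\e\sigma.
\]
\end{enumerate}
\end{thm}

Thus, for $T=\sigma^{2/3}\e^{-2/3}$ with any small fixed $\sigma$, the linear theory can be wrong at leading order even on the walls.

The proof rests on two observations. First, in the variables \eqref{eq:iso}, which are also used in \cite{Fradin}, there is no vertical transport and the nonlinear terms lose only horizontal derivatives. Second, at phase speeds with imaginary part at least $1/T$, the linear problem recovers such a derivative at the cost of one factor $T$. This estimate must hold without logarithmic loss, in norms that behave well under products. We obtain it from Howard's identity, \cite{Howard}, a duality argument, and a Lyapunov function in $r$. The Lyapunov function can grow inside the critical layer, and we compensate for this with a bounded arctangent weight. Such weights are the ghost weights of Alinhac, \cite{Alinhac}; for their use in shear flows see Zillinger, \cite{Zillinger}.

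\begin{rem}
The results require no assumption on neutral modes and no closeness to Couette flow. They do not cover an abrupt start, since the corrugation varies on the scale $T$; it may, for instance, be constant after $T/100$. They make no claim for large $\sigma$, where the wave is expected to break. The emission in Theorem \ref{thm:sharp} is quadratic, and we do not evaluate the cubic reflection of a single harmonic studied in \cite{BS}.
\end{rem}

\subsection{Outline of the article}
\begin{itemize}
\item Section \ref{sec:model} explains the scales in an explicit model, and Section \ref{sec:iso} rewrites \eqref{eq:B} as a system with quadratic nonlinearity.
\item Section \ref{sec:TG} contains the linear estimates.
\item Section \ref{sec:series} proves Theorem \ref{thm:exist}.
\item Section \ref{sec:limit} proves Theorems \ref{thm:abs} and \ref{thm:layer}, and Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}.
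\end{itemize}
From now on, $\delta=1/T\le1$, $\tau=\delta t$ and $\langle s\rangle=1+|s|$. Primes denote $r$-derivatives.

\section{Hydrostatic Couette flow}\label{sec:model}

Let $U(r)=r$, let $N$ be constant, and neglect the vertical acceleration. A linear wave proportional to $e^{ix+\delta t}$ then solves
\[
((r-i\delta)^2\eta')'+N^2\eta=0,\qquad\text{so that}\qquad \eta=\e(r-i\delta)^{-\frac12\pm i\mu}.
\]
Its amplitude changes by $e^{\mp\pi\mu}$ across a layer of thickness $\delta$, and
\[
\|\eta\|_{L^\infty}\sim\sigma\delta,\qquad\|\eta'\|_{L^1}\sim\sigma\delta,\qquad\|\eta'\|_{L^\infty}\sim\sigma.
\]
This suggests measuring displacements and velocities in $L^\infty(I)$, and their gradients in the norm
\[
\|f\|_Y=\|f\|_{L^\infty(I)}+\delta^{-1}\|f\|_{L^1(I)}.
\]
The only product estimate that we need is $\|fg\|_Y\le\|f\|_\infty\|g\|_Y$.

\section{The equations in isopycnal coordinates}\label{sec:iso}

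Let $D=\p_t+U(r)\p_x$ and define
\begin{gather}
m=w+v\eta_x,\qquad n=v+v\eta_r,\qquad q=n_x-m_r,\label{eq:mnq}\\
F_1=v\eta_x-w\eta_r,\qquad F_2=w\eta_x+v\eta_r,\qquad G=wq+U'v\eta_x.\label{eq:FG}
\end{gather}
We write $F=(F_1,F_2)$. The system to be solved is
\begin{equation}\label{eq:sys}
\begin{gathered}
n=D\eta+F_2,\qquad D\eta_r+m_x=\p_xF_1,\qquad Dq-U'm_x+N^2\eta_x=-\p_xG,\\
\p_t\langle m\rangle_x=0,\qquad \eta|_{r=a}=\e h(\delta t,x),\qquad\eta|_{r=b}=0.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:iso}
Suppose that $\eta,\eta_r,w,v,q$ and all their $(t,x)$-derivatives are continuous, that $|\eta_r|\le\frac12$, and that \eqref{eq:mnq}--\eqref{eq:sys} hold. Then \eqref{eq:iso} defines a $C^1$ solution of \eqref{eq:B} with material walls.
\end{lem}

\begin{proof}
Put $u_1=U+w$, $y=r+\eta$ and $\mathcal D=\p_t+u_1\p_x$. The first three equations of \eqref{eq:sys} read
\[
v=\mathcal Dy,\qquad \p_ty_r+\p_x(u_1y_r)=0,\qquad q_t+\p_x\big(u_1(q-U')+N^2y\big)=0.
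\]
Since $m_r=n_x-q$ and $w=(m-\eta_xD\eta)/(1+\eta_x^2)$, the functions $m,w,v$ are $C^1$. The first identity says that the curves $r=\text{const}$ are material, which gives the equation for $\theta$ and the boundary conditions. The second is incompressibility. For the momentum equation, set $\mathcal B=u_1(U+m)-\frac12(u_1^2+v^2)-\bar\theta y$. Differentiating $v=\mathcal Dy$ in $x$ and $r$, we find
\[
\mathcal Du_1\,dx+(\mathcal Dv-\bar\theta)\,dy=m_t\,dx+\big(n_t+u_1(q-U')+N^2y\big)\,dr+d\mathcal B.
\]
The right side is closed by the third identity. Its integral around the channel vanishes because $\p_t\langle m\rangle_x=0$. Hence it equals $-dP$ for a periodic $P$.
\end{proof}

Let $k\ne0$. For a mode proportional to $e^{ik(x-ct)}$, we have $D=ikW$ with $W=U-c$. Regarding $F,G$ as given, the first three equations of \eqref{eq:sys} become
\begin{equation}\label{eq:L}
m=-W\eta'+F_1,\qquad n=ikW\eta+F_2,\qquad (Wm)'=ikWn+N^2\eta+G,
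\end{equation}
and
\begin{equation}\label{eq:q}
q=ikn-m'=(U'm-N^2\eta-G)/W.
\end{equation}

\section{The Taylor--Goldstein equation with sources}\label{sec:TG}

In this section $k\in\mathbb Z\setminus\{0\}$, $\kappa=|k|$, $|\Im c|\ge\delta$, and $F,G$ are continuous. Constants depend only on $I,U,N$. The vector $V=(\eta,m)$ solves \eqref{eq:L} if and only if
\begin{equation}\label{eq:V}
V'=W^{-1}AV-k^2WEV+S,
\end{equation}
where
\[
A=\begin{pmatrix}0&-1\\N^2&-U'\end{pmatrix},\qquad E=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad S=\begin{pmatrix}F_1/W\\G/W+ikF_2\end{pmatrix}.
\]
We denote by $r_c$ the point of $I$ at which $|W|$ is smallest.

\subsection{A uniform estimate}

We use the norm
\[
\|V\|_X=\|(\eta,m,n)\|_\infty+\delta\|(\eta',k\eta,q)\|_Y.
\]
The first lemma reduces its control to that of $\|\eta\|_\infty$. The second is where the Miles--Howard condition enters.

\begin{lem}[Gradient bounds]\label{lem:grad}
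Every solution of \eqref{eq:L} satisfies
\[
\|(m,n)\|_\infty+\|(\eta',k\eta,q)\|_1\le C\NN,
\]
where $\NN=\|\eta\|_\infty+\kappa\max_{r\in\{a,b\}}|W\eta|+\|F\|_\infty+\delta^{-1}\|(F,G)\|_1$. Consequently, $\|V\|_X\le C(\NN+\|G\|_\infty)$.
\end{lem}

\begin{lem}[Howard's inequality]\label{lem:howard}
If $F=0$, then
\[
|\Im c|\int_I\frac{|\eta|^2+|m|^2}{|W|}\le C\|G\|_1\|\eta\|_\infty+C\max_{r\in\{a,b\}}|W||\eta||V|.
\]
\end{lem}

\begin{thm}[Uniform solvability]\label{thm:res}
The system \eqref{eq:L} has a unique solution for any given $\eta(a),\eta(b)$, and this solution is holomorphic in $c$. If $\eta(a)=\eta(b)=0$, then
\[
\|V\|_X\le C\|(F,G)\|_Y.
\]
\end{thm}

\begin{proof}
First let $F=0$ and $\eta(a)=\eta(b)=0$. Then $\|\eta\|_\infty^2\le2\int|\eta||m|/|W|$, so Lemma \ref{lem:howard} gives $\|\eta\|_\infty\le C\delta^{-1}\|G\|_1$. This proves uniqueness. Existence and holomorphy follow, as for any linear two-point boundary value problem. Lemma \ref{lem:grad} further gives
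\begin{equation}\label{eq:dual}
\|(\eta,W\eta',kW\eta)\|_\infty\le C\delta^{-1}\|G\|_1\qquad(F=0).
\end{equation}

Now let $F$ be arbitrary and $\eta(a)=\eta(b)=0$. If $-(W^2\chi')'+(k^2W^2-N^2)\chi=\tilde G$, we multiply the last equation of \eqref{eq:L} by $\chi$ and integrate by parts to obtain
\begin{equation}\label{eq:green}
\int_I\big(G\chi+F_1W\chi'+ikF_2W\chi\big)=[Wm\chi]_a^b+\int_I\tilde G\eta.
\end{equation}
For arbitrary continuous $\tilde G$, choose $\chi$ with zero boundary values and apply \eqref{eq:dual} to it. By duality, $\|\eta\|_\infty\le C\delta^{-1}\|(F,G)\|_1$. Lemma \ref{lem:grad} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:grad}]
The last assertion follows from the first by \eqref{eq:L}, \eqref{eq:q} and $|W|\ge\delta$. Put $\mathcal X=\int_I|V|/|W|$. The same equations give
\[
\|(\eta',q)\|_1\le C(\mathcal X+\NN).
\]
The function $\psi=W\eta$ satisfies $m=-\psi'+U'\eta+F_1$, $n=ik\psi+F_2$ and
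\[
-\psi''+k^2\psi=-q-(U'\eta)'+ikF_2-F_1'.
\]
The Dirichlet Green function $\mathcal G$ of $-\p_r^2+k^2$ obeys $|\p_r^i\p_s^j\mathcal G|\le C\kappa^{i+j-1}e^{-\kappa|r-s|}$ for $r\neq s$ and $i,j\in\{0,1\}$. The mixed derivative has in addition a Dirac mass on the diagonal. Therefore
\begin{align}
\|(\psi',k\psi)\|_\infty&\le C(\mathcal X+\NN),\notag\\
\|(\psi',k\psi)\|_1&\le C\kappa^{-1}(\mathcal X+\NN)+C\|F\|_1.\label{eq:psi}
\end{align}
It thus suffices to show that $\mathcal X+\kappa\|\eta\|_1\le C\NN$. For $\Lambda\ge1$, let $I_1=\{\kappa|W|\le\Lambda\}$ and $I_2=I\setminus I_1$.

\emph{Step 1: the set $I_2$.} Here $|W|^{-1}\le\min(\kappa/\Lambda,\delta^{-1})$ and $|\eta|\le\kappa|\psi|$. Hence $|V|\le C(|\psi'|+\kappa|\psi|+|F|)$, and \eqref{eq:psi} yields
\[
\int_{I_2}\Big(\frac{|V|}{|W|}+\kappa|\eta|\Big)\le\frac C\Lambda\mathcal X+C\NN,
\]
with $C$ independent of $\Lambda$. We fix $\Lambda$ so that $C/\Lambda\le\frac12$, and from now on allow constants to depend on $\Lambda$. If $I_1$ is not empty, it is an interval of length at most $C/\kappa$ containing $r_c$. In particular $\kappa\int_{I_1}|\eta|\le C\NN$. It remains to bound $\int_{I_1}|V|/|W|$.

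\emph{Step 2: the value at $r_c$.} Let $d=|W(r_c)|\in[\delta,\Lambda/\kappa]$. Let $J\subset I$ be an interval of length $\lambda d$ containing $r_c$, where $\lambda$ is a small constant. On $J$ we have $d\le|W|\le2d$, so \eqref{eq:V} gives
\[
\operatorname{osc}_Jm\le C\lambda\sup_J|m|+C\NN.
\]
Also $|\int_Jm|=|\int_J(F_1+U'\eta-\psi')|\le Cd\NN$. Fixing $\lambda$ small, we get $|V(r_c)|\le C\NN$.

\emph{Step 3: decay away from $r_c$.} The matrix $A$ has negative trace and positive determinant. Hence there is a smooth, real, positive definite $Q(r)$ with $A^TQ+QA=-\mathrm{Id}$. Let $\ell=(V^*QV)^{1/2}$, which is comparable to $|V|$. Then
\[
2\Re\big(W^{-1}V^*QAV\big)\le-\Re(W^{-1})|V|^2+C\frac{|\Im c|}{|W|^2}|V|^2.
\]
For $r>r_c$ we have $\Re W\ge0$, so that $\Re(W^{-1})\ge|W|^{-1}-|\Im c||W|^{-2}$. On $I_1$ we have $k^2|W|\le C\kappa$ and $|S|\le C\delta^{-1}(|F|+|G|)$. Thus, almost everywhere on $I_1\cap\{r>r_c\}$,
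\[
\ell'+\frac{\ell}{C|W|}\le C\Big(\frac{|\Im c|}{|W|^2}+\kappa\Big)\ell+C\delta^{-1}(|F|+|G|).
\]
We multiply by the decreasing weight
\[
\exp\Big(-C_1\arctan\frac{U(r)-\Re c}{|\Im c|}-C_1\kappa(r-r_c)\Big).
\]
It is bounded above and below on $I_1$, and for large $C_1$ its derivative absorbs the first term on the right. Integration and Step 2 give $\int_{I_1\cap\{r>r_c\}}\ell/|W|\le C\NN$. For $r<r_c$ we have $\Re W\le0$, and the same argument applies in the direction of decreasing $r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:howard}]
Following \cite{Howard}, let $\varphi=W^{1/2}\eta$. Then
\[
-(W\varphi')'+k^2W\varphi+\tfrac12U''\varphi-\frac{N^2-\frac14(U')^2}{W}\varphi=W^{-1/2}G.
\]
We multiply by $\bar\varphi$, integrate and take imaginary parts:
\[
|\Im c|\int_I\Big(|\varphi'|^2+k^2|\varphi|^2+\frac{N^2-\frac14(U')^2}{|W|^2}|\varphi|^2\Big)\le\int_I|G||\eta|+\big|[W\varphi'\bar\varphi]_a^b\big|.
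\]
The claim follows from \eqref{eq:H} and $W^{1/2}\varphi'=\frac12U'\eta-m$.
\end{proof}

\subsection{Behavior near the critical level}

Let $c_0=\frac12\min(|U(a)|,U(b))$. If $|c|\le c_0$, then $U(r_c)=\Re c$, the function $|W|$ is comparable to $|r-r_c|+|\Im c|$, and $|W|\ge c_0$ at $a$ and $b$. By \eqref{eq:H}, the matrix $A_c=A(r_c)/U'(r_c)$ is uniformly diagonalizable, with eigenvalues of real part $-\frac12$. Hence $W^{\pm A_c}=\exp(\pm A_c\log W)$ has norm at most $C|W|^{\mp1/2}$. The vector $z=W^{-A_c}V$ solves
\begin{equation}\label{eq:z}
z'=Bz+W^{-A_c}S,\qquad B=W^{-A_c}\Big(\frac{A-U'A_c}{W}-k^2WE\Big)W^{A_c},
\end{equation}
and $|B|\le C(1+k^2|W|)$. For $c=0$, we have
\begin{equation}\label{eq:eig}
A_0e_\pm=-\gamma_\pm e_\pm,\qquad\gamma_\pm=\tfrac12\mp i\mu,\qquad e_\pm=(1,\,U'(0)\gamma_\pm).
\end{equation}

\begin{lem}[Weighted bound]\label{lem:weight}
For all $c$ with $|\Im c|\ge\delta$, every solution of \eqref{eq:L} satisfies
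\[
(|r|+\delta)^{1/2}|V(r)|\le e^{C\kappa}\langle c/\delta\rangle^2\big(|\eta(a)|+|\eta(b)|+\delta^{1/2}\|(F,G)\|_Y\big).
\]
\end{lem}

\begin{lem}[The causal limit]\label{lem:limit}
Fix $k$ and $\hat c$ with $\sgn(k)\Im\hat c\ge1$. Let $c=\delta\hat c$ and $\delta\to0$. Then $W^{A_c}=W^{A_0}+o(|W|^{-1/2})$ uniformly on $I$. The propagator of $z'=Bz$ converges uniformly to the one for $c=0$, defined with the branch in \eqref{eq:causal}. The causal solutions are exactly the first components of $U^{A_0}z$, where $z$ solves this limit equation, and $z(0)=\alpha^+e_++\alpha^-e_-$. They exist and are unique for any prescribed values at $a$ and $b$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:weight}]
If $|c|>c_0$, we subtract from $\eta$ the affine function with the same boundary values. This changes $(F,G)$ by at most $C\kappa\langle c\rangle\delta^{-1}(|\eta(a)|+|\eta(b)|)$ in $Y$. The claim then follows from Theorem \ref{thm:res}, since $\delta^{-1}\le C|c/\delta|$.

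Let $|c|\le c_0$. We first show that the propagator of $z'=Bz$ is bounded by $e^{C\kappa}$. On the interval $\{\kappa|W|\le1\}$ we have $\int|B|\le C$. On its complement, the vector $(kW\eta,m)$ solves a linear system with coefficients $O(\kappa)$, and its length is comparable to $|z|$ up to powers of $\kappa$. Gronwall's inequality gives the bound.

In particular, the homogeneous solution with $V(b)=(0,1)$ has $e^{-C\kappa}\le|z|\le e^{C\kappa}$. Lemma \ref{lem:howard} then shows that
\[
e^{C\kappa}|\eta(a)|\ge e^{-C\kappa}\int_I\frac{|\Im c|}{|W|^2}.
\]
The integral is bounded below, and therefore
\begin{equation}\label{eq:nondeg}
|\eta(a)|\ge e^{-C\kappa}.
\end{equation}
The same holds with $a$ and $b$ exchanged. Finally, $\|W^{-A_c}S\|_1\le C\kappa\delta^{1/2}\|(F,G)\|_Y$. We solve \eqref{eq:z} by variation of constants and correct the boundary values with these two homogeneous solutions. This gives
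\[
\|z\|_\infty\le e^{C\kappa}\big(|\eta(a)|+|\eta(b)|+\delta^{1/2}\|(F,G)\|_Y\big).
\]
We conclude using $|V|\le C|W|^{-1/2}|z|$ and $|r|+\delta\le C\langle c/\delta\rangle|W|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
The first claim holds because $(A_c-A_0)\log W=O(\delta\langle\log\delta\rangle)$. The matrix $B$ stays bounded and converges for each $r\ne0$. It thus converges in $L^1$, and the propagators converge uniformly.

For any solution $\phi$ of the stationary equation, $z=U^{-A_0}(\phi,-U\phi')$ is Lipschitz on each side of $0$. By \eqref{eq:eig}, condition \eqref{eq:causal} says that both one-sided limits equal $\alpha^+e_++\alpha^-e_-$. So the causal solutions form a two-dimensional space. The bound \eqref{eq:nondeg} passes to the limit and shows that no nonzero element vanishes at both $a$ and $b$.
\end{proof}

\section{Convergence of the amplitude expansion}\label{sec:series}

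The term of order $j$ contains only wave numbers $|k|\le jK$. We place its Laplace transform on the line $\Re p=jK$, which plays the role of the shrinking radius of analyticity in Cauchy--Kovalevskaya arguments.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
\emph{Construction.} We write each coefficient of $\e^j$ as
\begin{equation}\label{eq:rep}
f^{(j)}=\sum_{|k|\le jK}\int_\R\hat f^{(j)}(k,\omega,r)e^{ikx+p\tau}\,d\omega,\qquad p=jK-i\omega.
\end{equation}
The function $h$ has such a representation with $j=1$ and Schwartz functions $\hat h_k(\omega)$. The product of terms of orders $i$ and $j-i$ is again of the form \eqref{eq:rep}, and its transform is a convolution in $(k,\omega)$. The sources $F^{(j)},G^{(j)}$ involve only lower orders and vanish for $j=1$.

For $k\ne0$, the phase speed is $c=i\delta p/k$. It satisfies
\[
|\Im c|\ge\delta,\qquad|c/\delta|\le jK+|\omega|.
\]
We define $\hat\eta^{(j)},\hat m^{(j)},\hat n^{(j)},\hat q^{(j)}$ by \eqref{eq:L} and \eqref{eq:q}, with $\hat\eta^{(1)}(a)=\hat h_k$ and all other boundary values zero. For $k=0$ we set $\hat\eta^{(j)}=\hat m^{(j)}=\hat q^{(j)}=0$ and $\hat n^{(j)}=\hat F_2^{(j)}$. Finally, we put
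\[
w^{(j)}=m^{(j)}-(v\eta_x)^{(j)},\qquad v^{(j)}=n^{(j)}-(v\eta_r)^{(j)}.
\]
Then \eqref{eq:mnq}--\eqref{eq:sys} hold at every order. The coefficients are real by the symmetry $(k,\omega)\mapsto(-k,-\omega)$.

\emph{Majorants.} Let $X_j(k,\omega)=\|\hat V^{(j)}\|_X+\|(\hat w^{(j)},\hat v^{(j)})\|_\infty$. Lemmas \ref{lem:weight} and \ref{lem:grad} give
\[
X_1\le\delta^{-1/2}M,\qquad M(k,\omega)=C\langle\omega\rangle^2|\hat h_k(\omega)|.
\]
Each term of \eqref{eq:FG} is a product of $w$ or $v$ with one of $\eta_x,\eta_r,q$. Hence, by Theorem \ref{thm:res}, for $j\ge2$,
\[
X_j+\|(\hat F^{(j)},\hat G^{(j)})\|_Y\le C\delta^{-1}\sum_{i=1}^{j-1}X_i*X_{j-i}.
\]
Since the Catalan numbers are bounded by $4^j$, it follows that
\begin{equation}\label{eq:maj}
X_j+\|(\hat F^{(j)},\hat G^{(j)})\|_Y\le C^j\delta^{1-3j/2}M^{*j}.
\end{equation}
Here $M$ is independent of $\delta$, and $\sum_k\int\langle\omega\rangle^sM^{*j}d\omega\le C_sj^{s+1}C^j$ for every $s$. Moreover, $\e^j\delta^{1-3j/2}=\delta\sigma^j$, and $|e^{p\tau}|\le e^{jK}$ for $\tau\le1$. For small $\sigma_0$, the series for $Z,m,n,\eta_r,q$ therefore converge uniformly on $\tau\le1$, together with all their $(t,x)$-derivatives, and
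\begin{equation}\label{eq:rough}
|Z|+|\eta_x|+|n_x|\le C\sigma\delta,\qquad|\eta_r|\le C\sigma,\qquad|\eta_r-\e\eta^{(1)}_r|\le C\sigma^2.
\end{equation}

\emph{Initial condition.} We claim that every coefficient vanishes for $\tau\le0$. By the Paley--Wiener theorem, this holds exactly when its transform is the boundary value of a function in the Hardy class $H^1$ of the half-plane $\Re p>jK$. For $j=1$, the transform of $h$ decays rapidly in that half-plane, and the solution operator is holomorphic and polynomially bounded there. For $j\ge2$, the sources vanish for $\tau\le0$ by induction, and the solution operator is bounded and holomorphic by Theorem \ref{thm:res}. This proves the claim.

Lemma \ref{lem:iso} now provides the solution. The difference of the velocities of two $C^1$ solutions is divergence free and tangent to the walls. Uniqueness therefore follows from the usual $L^2$ estimate and Gronwall's inequality.

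\emph{Weighted estimate.} By Lemma \ref{lem:weight}, \eqref{eq:maj} and $e^{C|k|}\le e^{CKj}$, we have
\begin{equation}\label{eq:wj}
(|r|+\delta)^{1/2}\,\e^j\big|(\eta^{(j)},m^{(j)},D\eta^{(j)})\big|\le C^j\e\sigma^{j-1}.
\end{equation}
By \eqref{eq:rough},
\begin{equation}\label{eq:wm}
|w-m|+|v-D\eta|\le C\sigma^2\delta^2=C\e\sigma\delta^{1/2}.
\end{equation}
After decreasing $\sigma_0$, we sum \eqref{eq:wj} over $j\ge2$ and obtain \eqref{eq:main}.
\end{proof}

\section{Absorption and the nonlinear critical layer}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
Fix $(k,\omega)$ and let $V$ be the homogeneous solution with $\eta(a)=1$ and $\eta(b)=0$. On $|r|\ge R\delta$ we have $\log W-\log U=O(1/R)$. By Lemma \ref{lem:limit},
\[
\sup_{|r|\ge R\delta}|r|^{1/2}|V-(\phi_k,-U\phi_k')|\to0\quad\text{as }\delta\to0,\ R\to\infty.
\]
Lemma \ref{lem:weight} permits dominated convergence in \eqref{eq:rep}. Since $w^{(1)}=m^{(1)}$ and $v^{(1)}=(U\p_x+\delta\p_\tau)\eta^{(1)}$, we get
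\begin{equation}\label{eq:lin}
\sup_{0\le\tau\le1,\ x\in\T}\ \sup_{|r|\ge R\delta}|r|^{1/2}|Z^{(1)}-Z^B|\to0.
\end{equation}
Together with \eqref{eq:main}, this is the first assertion.

At a fixed height $y$, incompressibility gives $\langle u_2\rangle_x=0$. Moreover, $u_1-U(y)=w-U'\eta+O(\e^2)$ and $\langle\eta^B\p_x\eta^B\rangle_x=0$. Up to an error $O(\sigma)+o(1)$, the flux $\e^{-2}\langle u_1u_2\rangle_x$ therefore equals
\[
-U^2\langle\p_r\eta^B\p_x\eta^B\rangle_x=-2\sum_{k\ge1}k|h_k|^2\,U^2\Im(\phi_k'\bar\phi_k).
\]
The Wronskian $U^2\Im(\phi_k'\bar\phi_k)$ is constant on each side of $0$. We evaluate it as $r\to0$, using Lemma \ref{lem:limit}. For $k>0$, it equals
\[
\begin{cases}\mu U'(0)\big(|\alpha_k^+|^2-|\alpha_k^-|^2\big),&r>0,\\
-\mu U'(0)\big(e^{2\pi\mu}|\alpha_k^+|^2-e^{-2\pi\mu}|\alpha_k^-|^2\big),&r<0.\end{cases}
\]
The first expression vanishes because $\phi_k(b)=0$. Hence $|\alpha_k^+|=|\alpha_k^-|$, and this number is positive since $\phi_k\ne0$. The same holds for $k<0$ because $\phi_{-k}=\bar\phi_k$. The flux formula follows.
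\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:layer}]
We show by induction on $j$ that, for each $(k,\omega)$, the functions
\begin{equation}\label{eq:ind}
\delta^{3j/2-1}(\hat\eta^{(j)},\hat m^{(j)},\hat w^{(j)})(\delta R),\qquad\delta^{3j/2}(\p_r\hat\eta^{(j)},\hat q^{(j)})(\delta R)
\end{equation}
converge locally uniformly in $R$, with limits determined by $\lim\delta^{i\mu}$.

Let $s_\delta(R)=\delta^{3j/2-1}(\hat F_1^{(j)},\hat G^{(j)})(\delta R)$. By \eqref{eq:maj}, $s_\delta$ is bounded in $L^1(dR)$, and the terms $v\eta_x$ contribute $O(\delta)$ to $s_\delta$ and to \eqref{eq:ind}. The induction hypothesis and dominated convergence in the convolution show that $s_\delta$ converges locally uniformly. The case $k=0$ is now clear.

For $k\ne0$, consider $\tilde z=\delta^{3(j-1)/2}z$. In \eqref{eq:z}, the contribution of $F_2$ to the source of $\tilde z$ is $O(\delta^{1/2})$ in $L^1(dr)$. The rest of the source is the measure
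\[
\delta^{-\frac12-A_c}\,(W/\delta)^{-1-A_c}\,s_\delta(R)\,dR.
\]
The first factor converges because $\delta^{i\mu}$ does. The second converges locally uniformly and is $O(\langle R\rangle^{-1/2})$, so the tails are uniformly small. The density therefore converges in $L^1(dR)$. By variation of constants and Lemma \ref{lem:limit}, the boundary conditions give a linear system for $\tilde z(a)$ that converges to an invertible one. Hence $\tilde z(\delta R)$ converges locally uniformly. The convergence of \eqref{eq:ind} follows from $V=W^{A_c}z$, \eqref{eq:L} and \eqref{eq:q}.

The majorants \eqref{eq:maj} allow us to sum over $j,k$ and integrate in $\omega$. Thus $\eta/\delta$, $m/\delta$, $w/\delta$, $\eta_r$ and $q$ converge locally uniformly in $(\tau,x,R)$, with all their $(\tau,x)$-derivatives. By \eqref{eq:rough} and \eqref{eq:wm}, the limit of $q=n_x-m_r$ is $-\p_Rw_*$. We divide the second and third equations of \eqref{eq:sys} by $\delta$ and pass to the limit to obtain \eqref{eq:hyd}.
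\end{proof}

\section{Breakdown of the linear theory}\label{sec:sharp}

The second part of Theorem \ref{thm:sharp} is an echo effect, as in \cite{GOM}: two waves absorbed at different times interact in the layer and emit their difference harmonic. The following lemma computes it. A subscript $k$ denotes the Fourier coefficient in $x$.

\begin{lem}[The emitted wave]\label{lem:echo}
Let $h$ be as in Theorem \ref{thm:sharp}(2), with $k_0(\mu)\ge3$ sufficiently large. There are constants $\beta_a,\beta_b,C_+,C_-$, with $C_+\ne0$, such that
\[
\delta^{3/2}\big(\beta_bU(b)m^{(2)}_k|_{r=b}-\beta_aU(a)m_k^{(2)}|_{r=a}\big)=\sum_\pm C_\pm\delta^{\pm i\mu}\int_0^\tau s^{\gamma_\pm}g(\tau-s)\,ds+o(1)
\]
as $\delta\to0$, uniformly for $\tau\in[0,1]$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) Choose $k>0$ and $\tau\le1$ with $h_k(\tau)\ne0$. For $r<0$, the moduli of the two terms of $\phi_k$ in \eqref{eq:causal} differ by the factor $e^{2\pi\mu}$. Hence $|\phi_k|$ is comparable to $|r|^{-1/2}$ for small $r<0$. By \eqref{eq:lin}, there are fixed $1\ll R_1\ll R_2$ such that the values of $\eta_k^{(1)}$ at $-R_1\delta$ and $-R_2\delta$ differ by at least $\delta^{-1/2}/C$ for small $\delta$. Thus $\e\sup|\eta_r^{(1)}|\ge\sigma/C$, and we conclude by \eqref{eq:rough}.

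(2) We use Titchmarsh's theorem, \cite{Titchmarsh}: if $g_1,g_2\in L^1(0,1)$ and $g_1*g_2=0$ on $(0,1)$, then $g_1=0$ a.e.\ on $(0,\lambda)$ and $g_2=0$ a.e.\ on $(0,1-\lambda)$ for some $\lambda\in[0,1]$. Since $C_+\ne0$, for $|\zeta|=1$ the kernel $\sum_\pm C_\pm\zeta^{\pm1}s^{\gamma_\pm}$ does not vanish identically on any interval. Its convolution with $g$ therefore has positive maximum modulus on $[0,1]$. By compactness, this maximum is bounded below uniformly in $\zeta$. Lemma \ref{lem:echo} now shows that $\e^2|m_k^{(2)}|\ge\e\sigma/C$ at some time on one of the walls, provided $\delta$ is small. We have $m_k^{(1)}=0$. By \eqref{eq:wj} and \eqref{eq:wm}, the remaining part of $w_k$ on the walls is $O(\e\sigma^2+\e\sigma\delta^{1/2})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:echo}]
\emph{Step 1: reduction to a trilinear integral.} At second order, the mode $k_3=k$ is generated only by $k_1=k+1$ and $k_2=-1$. Let $p_i=K-i\omega_i$ for $i=1,2$, and let $p_3=p_1+p_2$. Put $\hat c_i=ip_i/k_i$ and $W_i=U-\delta\hat c_i$.

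Let $\eta_i$ be homogeneous solutions of \eqref{eq:L} with these parameters, and let $w_i=-W_i\eta_i'$. For $i=1,2$, we take the boundary values $1$ and $0$. For $i=3$, we take the boundary values $\beta_a,\beta_b$ of the causal solution with $(\alpha^+,\alpha^-)=(0,1)$.

We apply \eqref{eq:green} with $\chi=\eta_3$ and invert the transform. By Lemma \ref{lem:weight} and \eqref{eq:maj}, replacing $W_3$ by $U$ on the walls causes a negligible error. The left side in the lemma is therefore
\begin{equation}\label{eq:inv}
\iint\delta^{3/2}\mathcal J\,\hat h_{k_1}(\omega_1)\hat h_{k_2}(\omega_2)e^{p_3\tau}\,d\omega_1d\omega_2+o(1).
\end{equation}
Here $\mathcal J=\int_I(G\eta_3-F_1w_3+ikF_2W_3\eta_3)$, and $F,G$ are the mixed terms of \eqref{eq:FG} formed from the first two solutions.

Let $\rho=|r|+\delta$. Lemma \ref{lem:weight} and \eqref{eq:V} give
\[
|\eta_i|+|w_i|\lesssim\rho^{-1/2},\qquad|\eta_i'|+|w_i'|\lesssim\rho^{-3/2},\qquad\rho\lesssim|W_i|\lesssim\rho,
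\]
with constants polynomial in $\omega_1,\omega_2$. Since $v_i=ik_iW_i\eta_i$ and $q_i=ik_iv_i-w_i'$, we have
\[
G=-(w_1w_2)'+O(1),\qquad F_1=-w_1\eta_2'-w_2\eta_1'+O(1),\qquad F_2=O(\rho^{-1}).
\]
One integration by parts yields
\[
\mathcal J=-\int_Iw_1w_2w_3\Big(\frac1{W_1}+\frac1{W_2}+\frac1{W_3}\Big)dr+O(1).
\]

\emph{Step 2: the limit $\delta\to0$.} Substitute $U(r)=\delta R$. By Lemma \ref{lem:limit}, for fixed $R$,
\[
\delta^{1/2}w_i=U'(0)\sum_\pm\gamma_\pm\alpha_{(i)}^\pm\delta^{\pm i\mu}(R-\hat c_i)^{-\gamma_\pm}+o(1),
\]
where $\alpha_{(i)}^\pm=\alpha_{k_i}^\pm\ne0$ for $i=1,2$, and $(\alpha_{(3)}^+,\alpha_{(3)}^-)=(0,1)$. The rescaled integrand is $O(\langle R\rangle^{-5/2})$. Up to $o(1)$, the quantity $\delta^{3/2}\mathcal J$ is hence a linear combination, with fixed nonzero coefficients, of the terms
\[
\delta^{i\mu(\nu_1+\nu_2+\nu_3)}\int_\R\prod_{i=1}^3(R-\hat c_i)^{-\gamma_{\nu_i}}\sum_{i=1}^3\frac{1}{R-\hat c_i}\,dR,\qquad\nu_1,\nu_2\in\{\pm1\},\quad\nu_3=-1.
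\]
Write $\mathcal I(\lambda_1,\lambda_2,\lambda_3)=\int_\R\prod_i(R-\hat c_i)^{-\lambda_i}dR$. For the signs $(-,-,-)$, the integrand is a total derivative and the term vanishes. The phase $\delta^{i\mu}$ occurs only for $(+,+,-)$. Subtracting a total derivative, we find that this integral equals
\begin{equation}\label{eq:plus}
(1-\gamma_-/\gamma_+)\,\mathcal I(\gamma_+,\gamma_+,\gamma_-+1).
\end{equation}
Its exponents add up to $\gamma_++2$. The other two terms carry the phase $\delta^{-i\mu}$ and are sums of integrals $\mathcal I$ whose exponents add up to $\gamma_-+2$.

\emph{Step 3: evaluation.} For $\Re\lambda>0$, we have
\[
(R-\hat c_i)^{-\lambda}=\frac{e^{i\pi\lambda\sgn(k_i)/2}}{\Gamma(\lambda)}\int_0^\infty\xi^{\lambda-1}e^{-p_i\xi/|k_i|}e^{-i\sgn(k_i)R\xi}\,d\xi.
\]
In each of our integrals $\mathcal I$, the three densities are integrable, and the one with $\Re\lambda=\frac32$ is also bounded and continuous. Fourier inversion thus applies and imposes $\xi_2=\xi_1+\xi_3$. Put $\xi_1=\vartheta s$ and $\xi_3=(1-\vartheta)sk/(k+1)$. Then
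\[
\xi_2=\frac{(k+\vartheta)s}{k+1},\qquad\sum_{i=1}^3\frac{p_i\xi_i}{|k_i|}=s\Big(\frac{p_1}{k+1}+p_2\Big).
\]
Consequently,
\[
\mathcal I(\lambda_1,\lambda_2,\lambda_3)=C_{\lambda,k}\,\mathcal E_{\lambda,k}\int_0^\infty s^{\lambda_1+\lambda_2+\lambda_3-2}e^{-s(p_1/(k+1)+p_2)}\,ds,
\]
where $C_{\lambda,k}\ne0$ is independent of $p_1,p_2$, and
\[
\mathcal E_{\lambda,k}=\int_0^1\vartheta^{\lambda_1-1}(1-\vartheta)^{\lambda_3-1}\Big(1+\frac\vartheta k\Big)^{\lambda_2-1}d\vartheta.
\]
As $k\to\infty$, this tends to $\Gamma(\lambda_1)\Gamma(\lambda_3)/\Gamma(\lambda_1+\lambda_3)\ne0$. We choose $k_0(\mu)$ so that $\mathcal E_{\lambda,k}\ne0$ for the exponents in \eqref{eq:plus} and all $k\ge k_0$.

We insert these formulas into \eqref{eq:inv}. The errors tend to zero uniformly in $\tau$ by dominated convergence, since $\hat h$ decays rapidly. The main terms are
\[
\sum_\pm C_\pm\delta^{\pm i\mu}\int_0^\infty s^{\gamma_\pm}f\Big(\tau-\frac s{k+1}\Big)g(\tau-s)\,ds,\qquad C_+\ne0.
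\]
If $\tau\le1$ and $g(\tau-s)\ne0$, the argument of $f$ lies in $[\frac12,1]$, where $f=1$. This proves the lemma.
\end{proof}

\end{document}
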